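\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{key}[thm]{Key Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notarem}[thm]{Notation and Remarks}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notconv}[thm]{Notational Convention}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\supp}{\operatorname{supp}}
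\newcommand{\R}{\mathbf{R}}
\newcommand{\af}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\lf}{\mathfrak l}
\newcommand{\uf}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\I}{\mathcal I}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}

\begin{document}

\title[Maximal symmetry in the large]{Einstein solvmanifolds have maximal symmetry in their quasi-isometry class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gordon and Jablonski showed that an Einstein metric of negative Ricci curvature on a solvable Lie group is maximally symmetric among the left-invariant metrics on that group. We prove that it is maximally symmetric in its whole quasi-isometry class: every cobounded quasi-action on an Einstein solvmanifold $X$ is quasi-conjugate to an isometric action on $X$. In particular, every compactly generated locally compact group quasi-isometric to $X$ acts properly and cocompactly on $X$ by isometries.
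\end{abstract}

By work of B\"ohm and Lafuente \cite{BL}, every connected homogeneous Einstein manifold of negative Ricci curvature is isometric to a simply-connected solvable Lie group with a left-invariant metric. We call these manifolds \emph{Einstein solvmanifolds}. They include the Einstein symmetric spaces of noncompact type, but most of them are not symmetric. Gordon and Jablonski \cite{GJ} discovered that an Einstein solvmanifold $(S,g)$ is maximally symmetric: the isometry group of any left-invariant metric on $S$ is conjugate into $\Isom(S,g)$ by an automorphism of $S$.

In this article we show that the competing geometry need not be left-invariant, homogeneous or Riemannian.

\begin{thm}[\textbf{Main Theorem}]\label{mt}
Let $X$ be an Einstein solvmanifold. Every cobounded quasi-action of a group on $X$ is quasi-conjugate to an isometric action on $X$.
\end{thm}

The terms are explained in Definition~\ref{def.qa}. No hypothesis is made on the rank of $X$ or on the group, and the quasi-action need not be proper.

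\subsection*{Maximal symmetry in the large}
One cannot compare a metric on $\R^n$ with all other metrics, since there are too many proper actions on $\R^n$. Left-invariance is one way to narrow the comparison. A much weaker restriction is to fix only the large-scale geometry.

\begin{defin}\label{def.qa}
A \emph{quasi-action} of a group $G$ on a metric space $X$ is a family $(f_\gamma)_{\gamma\in G}$ of quasi-isometries of $X$, with common constants, such that $d(f_\gamma f_{\gamma'}p,f_{\gamma\gamma'}p)$ is bounded independently of $\gamma,\gamma',p$. It is \emph{cobounded} if $X$ lies within finite distance of some orbit $\{f_\gamma p\}$. It is \emph{quasi-conjugate} to an isometric action $\sigma$ on $X$ if there is a quasi-isometry $q$ of $X$ with $d(qf_\gamma p,\sigma(\gamma)qp)$ bounded independently of $\gamma,p$.
\end{defin}

A cobounded isometric action on any space quasi-isometric to $X$ gives a cobounded quasi-action on $X$. Thus the Main Theorem says that the Einstein metric realizes the symmetries of all such spaces.

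\subsection*{Earlier work}
Maximal symmetry has been extended to unimodular solvable groups by Jablonski \cite{Ja} and, at the level of isometry algebras, to Ricci solitons by Gordon and Jablonski \cite{GJ2}. These results compare left-invariant metrics on a fixed group.

For symmetric spaces the Main Theorem is due to Kleiner and Leeb \cite{KL1,KL2}, building in rank one on work of Sullivan, Tukia \cite{Tu2}, Pansu \cite{Pa}, Chow, Hinkkanen, Gabai, Casson--Jungreis and Markovic. Dymarz, Fisher and Xie proved the analogous statement for rank-one solvable groups of Carnot type \cite{DFX1} and, with an extra hypothesis in one case, of Carnot-by-Carnot type \cite{DFX2}. We know of no published result covering an irreducible nonsymmetric Einstein solvmanifold of higher rank. We use \cite{GJ}, \cite{KL2} and \cite{DFX1}, and do not reprove them.

\subsection*{Outline of the proof of Main Theorem~\ref{mt}}
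Write $X=(S,g)$ with $S=N\rtimes A$ of Iwasawa type, and let $h:S\to\af$ be the height function (see~\ref{nota.iw}). The geometric part of the proof is the following description of all quasi-isometries of $X$.

\begin{key}\label{key}
Let $X$ be an Einstein solvmanifold and $f$ a quasi-isometry of $X$.
\begin{enumerate}
\item Up to bounded distance, $f$ is a product of quasi-isometries between irreducible factors of $X$.
\item The only isometry of $X$ at finite distance from the identity is the identity.
\item If $X$ is irreducible and is not of Carnot type, there is an isometry $\iota$ such that $h\circ\iota\circ f-h$ is bounded.
\end{enumerate}
The bounds depend only on $X$ and the constants of $f$.
\end{key}

Its proof follows the pattern of Mostow and Kleiner--Leeb \cite{KL1}. Using results of Kleiner and Lang \cite{KLa}, we let $f$ act on a graph of chambers at infinity. This graph is usually not a building and has a distinguished chamber. If quasi-isometries move that chamber to a neighbor, we construct a simple Lie group of rank one that does the same. The theorem of \cite{GJ} then places this group in $\Isom(X)$.

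The Key Lemma turns a quasi-action into an action by bi-Lipschitz maps on the nilradical $N_2$ of $\Isom(X)$. The analytic part of the proof shows that a random bi-Lipschitz map of $N_2$, with law invariant under translations and dilations, is an automorphism. This replaces the differentiation theorems behind Tukia's method, which are not available for general gradings. A coupling argument then makes the action affine, and a last application of \cite{GJ} makes it isometric.

\subsection*{Organization}
Section~\ref{sec.cons} derives consequences of the Main Theorem, and Section~\ref{sec.back} contains background. In Section~\ref{sec.main} we prove the Main Theorem, assuming the Key Lemma and the result on random maps. The latter is proved in Section~\ref{sec.tech} and the Key Lemma in Section~\ref{sec.key}. Section~\ref{sec.ext} shows that the hypotheses are needed.

\section{Groups and metrics quasi-isometric to an Einstein solvmanifold}\label{sec.cons}

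Let $X=(S,g)$ be an Einstein solvmanifold and $\I=\Isom(X)$. Since $X$ is contractible, the maximal compact subgroups of $\I$ are the isotropy groups. The proofs in this section use the Main Theorem only for the given $X$.

\begin{cor}\label{cor.lc}
Let $G$ be a compactly generated locally compact group quasi-isometric to $X$. Then there is a continuous proper homomorphism $\sigma:G\to\I$ with cocompact image. This applies to $G=\Isom(Y)$ for every proper geodesic space $Y$ that is quasi-isometric to $X$ and has cocompact isometry group.
\end{cor}

\begin{proof}
Left translations give a cobounded quasi-action of $G$ on $X$. The Main Theorem gives a homomorphism $\sigma$ and a coarsely equivariant quasi-isometry $G\to X$. Let $\gamma_i\to1$. For each $\gamma\in G$, the elements $\gamma^{-1}\gamma_i\gamma$ eventually lie in a fixed compact neighborhood of $1$. So there is $C$ such that, for each $p\in X$, eventually $d(\sigma(\gamma_i)p,p)\le C$. Every limit point of $\sigma(\gamma_i)$ is therefore trivial by Key Lemma~\ref{key}(2), and $\sigma$ is continuous. The other assertions hold because the orbit map is a quasi-isometry.
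\end{proof}

\begin{cor}\label{cor.hom}
Let $(M,g')$ be a contractible homogeneous Riemannian manifold quasi-isometric to $X$. Then there is a diffeomorphism $\psi:M\to X$ with
$$\Isom(M,g')\subset\Isom(M,\psi^*g).$$
\end{cor}

\begin{proof}
Write $M=G/K$ with $G=\Isom(M,g')$, so that $K$ is a maximal compact subgroup. With $\sigma$ as above, $\sigma(K)$ fixes a point of $X$, whose stabilizer in $G$ is compact and hence equals $K$. The orbit map $\psi:M\to X$ is an equivariant injective immersion and a quasi-isometry. Both manifolds are uniformly contractible, so $\psi$ is a proper homotopy equivalence. Hence the dimensions agree and $\psi$ is a diffeomorphism.
\end{proof}

\begin{remark}\label{rem.isom}
If $M$ is also an Einstein solvmanifold, then $g'$ and $\psi^*g$ are left-invariant Einstein metrics on one solvable group. By Proposition~\ref{prop.heb}, $M$ and $X$ are then isometric up to scaling.
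\end{remark}

\section{Background}\label{sec.back}

\begin{notconv}
Lie algebras are denoted by fraktur letters. We write $p\approx q$ if $d(p,q)$ is bounded, and $O(1)$ for a bounded quantity, when the bound depends only on $S$ and the constants of the maps involved. The symbol $f^{-1}$ denotes a quasi-inverse. All left-invariant metrics on $S$ are bi-Lipschitz equivalent, so these notions do not depend on the metric.
\end{notconv}

\subsection{Einstein solvmanifolds and their isometry groups}

\begin{notarem}\label{nota.iw}
A simply-connected Lie group $S=N\rtimes A$ is of \emph{Iwasawa type} if $N$ is nilpotent, $A$ is abelian, $\af$ acts faithfully and diagonalizably on $\n=\bigoplus_{\beta\in\Delta}\n_\beta$, and the cone
$$c_0=\{v\in\af:\beta(v)>0\text{ for all }\beta\in\Delta\}$$
is nonempty. Its \emph{rank} is $k=\dim\af$. We write points as $xe^v$ with $x\in N$, $v\in\af$, and set $h(xe^v)=v$. For $y\in N$, let $y_\beta$ be the components of $\log y$ and $\supp y=\{\beta:y_\beta\ne0\}$. We use the standard estimate
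\begin{equation}\label{dist}
1+d(e^v,ye^{v'})\asymp 1+|v-v'|+\max_\beta\big(\log\|y_\beta\|-\beta(v)\big)^+.
\end{equation}
(For the upper bound, conjugate into the unit ball by $\exp c_0$. For the lower bound, use that $\Ad$ grows at most exponentially.)

We call $S$ \emph{irreducible} if $\Delta$ is not the union of two nonempty sets with independent spans. In general $S$ is a direct product of irreducible groups $S^{(j)}=N^{(j)}\rtimes A^{(j)}$. We say $S$ is of \emph{Carnot type} if $k=1$ and $\n$ is generated by the root space of the smallest root.
\end{notarem}

\begin{prop}[Heber \cite{He}, Lauret \cite{La}]\label{prop.heb}
Every Einstein solvmanifold is isometric to some $(S,g)$ with $S$ of Iwasawa type, where $\af$ and the $\n_\beta$ are mutually orthogonal and $g|_\af$ is a multiple of $\tr(\ad v)^2$. Any two left-invariant Einstein metrics of negative Ricci curvature on a solvable group are isometric up to scaling.
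\end{prop}

Hence $X=(S,g)$ is the Riemannian product of the Einstein solvmanifolds $X^{(j)}=S^{(j)}$, its \emph{irreducible factors}. Recall that a \emph{pre-Einstein derivation} of a Lie algebra is a real diagonalizable derivation $\varphi$ with $\tr(\varphi D)=\tr D$ for all derivations $D$.

\begin{thm}[Gordon--Jablonski \cite{GJ}]\label{thm.gj}
Let $X=(S,g)$ be as above.
\begin{enumerate}
\item For each left-invariant metric $g'$ on $S$ there is $\psi\in\Aut(S)$ with $\psi\Isom(S,g')\psi^{-1}\subset\I$.
\item After conjugating $A$, we have $S=S_1\ltimes S_2$ with $S_i=N_iA_i$ and $A=A_1A_2$. Here $S_2$ is normal in $\I$, and $S_1$ is an Iwasawa subgroup of a connected semisimple subgroup $G_1\subset\I$ of noncompact type that commutes with $A_2$.
\item If $S_2$ is trivial, $X$ is symmetric. Otherwise $N_2$ is the nilradical of an Einstein solvmanifold, and some $H_2\in\af_2$ acts on $\n_2$ as a pre-Einstein derivation.
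\end{enumerate}
\end{thm}

These are Theorem 0.1, Lemmas 3.4 and 3.6, and Proposition 5.6 of the July 2015 arXiv version of \cite{GJ}. They apply to $S$ itself, which is in standard position because its roots are real.

\begin{remark}\label{rem.comp}
A maximal compact subgroup of $\Aut(S)$ meets every component and preserves a left-invariant metric. By (1), every component of $\Aut(S)$ therefore meets $\I$. So in (1) we may take $\psi$ in the identity component $\Aut(S)_0$.
\end{remark}

\begin{prop}[Nikolayevsky {\cite[Theorem 1]{Ni}}]\label{prop.nik}
If $\varphi$ is a pre-Einstein derivation of the nilradical of an Einstein solvmanifold, then $\varphi$ has positive eigenvalues and $\ad\varphi$ has nonnegative eigenvalues on the algebra of derivations.
\end{prop}

\subsection{Known results on quasi-isometries}

\begin{prop}\label{prop.known}
Let $S$ be of Iwasawa type.
\begin{enumerate}
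\item \textup{\cite{KL2}} A cobounded quasi-action on an irreducible symmetric space of noncompact type is quasi-conjugate to an isometric action on it.
\item \textup{\cite[Corollary 1.2]{DFX1}} If $S$ is of Carnot type, a cobounded quasi-action on $S$ is quasi-conjugate to an isometric action for some left-invariant metric on $S$.
\item \textup{\cite{CP,LX}} If $S$ has rank one and is not of Carnot type, each quasi-isometry $f$ of $S$ satisfies $h\circ f=h+b+O(1)$ for some $b\in\af$.
\end{enumerate}
\end{prop}

In boundary terms, (3) says that $f$ fixes the distinguished point at infinity and induces a quasi-similarity of $N$. This is due to Carrasco Piaggio \cite{CP}. The uniformity of the constant is the quantitative theorem of Le Donne and Xie \cite[Lemma 3.5]{LX}.

\subsection{Nonpositive curvature}

The following is a case of the work of Azencott and Wilson \cite{AW}.

\begin{lemma}\label{lem.npc}
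A group $S$ of Iwasawa type has a left-invariant metric of nonpositive curvature for which $\af$ and the $\n_\beta$ are mutually orthogonal. The cosets $xA$ are flats of maximal dimension.
\end{lemma}

\begin{proof}
Since $c_0\neq\emptyset$, we can choose the inner product on $\af$ so that $\langle\beta,\gamma\rangle>0$ for all roots. For $v\in\af$ and $Y\in\n_\beta$ we have $\nabla_v=0$, so $R(v,Y)=-\beta(v)\nabla_Y$. The curvature operator thus vanishes on $Z=\Lambda^2\af\oplus\bigoplus_\beta\ker\beta\wedge\n_\beta$. If the bracket of $\n$ is replaced by zero, its eigenvalues on $Z^\perp$ are among the numbers $-\langle\beta,\gamma\rangle$. Multiplying the metric on $\n$ by a large constant makes the bracket small, so the operator stays negative definite on $Z^\perp$.

The cosets $xA$ are flats. The tangent space $E$ of any flat through $e$ has $\Lambda^2E\subset Z$. So either $E\subset\af$, or $E$ projects onto a line in $\n$ and $E\cap\af$ lies in some $\ker\beta$. In both cases $\dim E\le k$.
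\end{proof}

\begin{prop}\label{prop.kl}
Give $S$ the metric of Lemma~\ref{lem.npc}, and let $k\ge2$.
\begin{enumerate}
\item \textup{\cite[Theorems A and C]{Kl}} For every open subset $O$ of an asymptotic cone $S_\infty$ of $S$, we have $H_{k+1}(S_\infty,O)=0$.
\item \textup{\cite[Theorems 1.4, 1.5 and 1.10]{KLa}} The limit set $\Lambda(Q)\subset\partial S$ of a $k$-dimensional quasiflat $Q$ is compact in the Tits metric. The set $Q$ and the union of the rays from $e$ to $\Lambda(Q)$ lie within sublinear distance of each other.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem.par}
Let $G\subset GL(V)$ be a closed connected group that is self-adjoint for some inner product and is generated by its positive definite elements. If $\phi G$ is at finite Hausdorff distance from $G$ for a left-invariant metric on $GL(V)$, then $\phi$ normalizes $G$.
\end{lemma}

\begin{proof}
The orbit $Y$ of the base point of $GL(V)/O(V)$ under $G$ is totally geodesic, and $G$ is generated by the transvections $e^{tE}$ along geodesics of $Y$. Each geodesic of $\phi Y$ stays near $Y$, so it is parallel to a geodesic of $Y$. For parallel geodesics $e^{-tE}e^{tE'}$ is bounded, and this forces $E=E'$ because both are real diagonalizable. Hence $\phi G\phi^{-1}\subset G$, and equality holds by dimension.
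\end{proof}

\subsection{Fibered quasi-isometries}

\begin{notarem}\label{nota.gr}
A \emph{graded group} is a simply-connected nilpotent Lie group $N$ with a grading $\n=\bigoplus_{\lambda>0}V_\lambda$. The dilation $\delta_t$ acts on $V_\lambda$ by $e^{\lambda t}$. Set $|y|=\max_\lambda\|(\log y)_\lambda\|^{1/\lambda}$. A homeomorphism $F$ between graded groups is \emph{$K$-bi-Lipschitz} if
$$K^{-1}|x^{-1}y|\le|F(x)^{-1}F(y)|\le K|x^{-1}y|.$$
A continuous homomorphism with $|\phi(y)|\le K|y|$ is graded, that is, it commutes with the dilations.

Let $\B_K$ be the compact space of $K$-bi-Lipschitz maps $N\to N'$ with $F(e)=e$. The amenable group $R=N\rtimes\{\delta_t\}$ acts on it on the right by
$$(F\cdot x)(y)=F(x)^{-1}F(xy),\qquad F\cdot\delta_t=\delta_t^{-1}F\delta_t.$$
\end{notarem}

\begin{defin}\label{def.fib}
Let $S$ be of Iwasawa type and $0\ne H\in\overline{c_0}$. Then $S=N^H\rtimes P$, where $\n^H=\sum_{\beta(H)>0}\n_\beta$ and $P$ is the centralizer of $H$. Let $\pr:S\to P$ be the projection and $\tau:P\to\Aut(N^H)$ the conjugation action. Grade $N^H$ by $\delta_t=\tau(e^{tH})$. A quasi-isometry $f$ of $S$ is \emph{$H$-fibered} if there is a quasi-isometry $\bar f$ of $P$ with
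$$\pr\circ f\approx\bar f\circ\pr,\qquad \bar f(ze^{tH})\approx\bar f(z)e^{tH}.$$
\end{defin}

\begin{lemma}\label{lem.bdry}
If $f$ is $H$-fibered, there is a unique homeomorphism $F$ of $N^H$ with $f(xz)\approx F(x)\bar f(z)$ for $x\in N^H$, $z\in P$. The maps $\tau(\bar fz)^{-1}F\tau(z)$ are $K$-bi-Lipschitz, with $K=O(1)$.
\end{lemma}

\begin{proof}
Put $z'=\bar f(z)$ and write $f(xze^{-nH})\approx x_nz'e^{-nH}$ with $x_n\in N^H$. Then $|\tau(z')^{-1}(x_n^{-1}x_{n+1})|=O(e^{-n})$. So $x_n$ has a limit $F(x)$, and $f(xze^{-tH})\approx F(x)z'e^{-tH}$ for $t\ge0$. Two rays $xze^{-tH}$ stay at finite distance exactly when they have the same $x$. Hence $F(x)$ is unique and independent of $z$, and $f^{-1}$ provides the inverse of $F$. Finally, $|\tau(z)^{-1}(x^{-1}x')|=O(e^t)$ means that $xze^{tH}\approx x'ze^{tH}$. This is equivalent to $F(x)z'e^{tH}\approx F(x')z'e^{tH}$, which gives the last statement.
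\end{proof}

\section{The Main Theorem}\label{sec.main}

In this section we assume Key Lemma~\ref{key} and the following proposition, which is proved in Section~\ref{sec.tech}.

\begin{prop}\label{prop.lin}
Let $N$ be a graded group and $m$ an ergodic $R$-invariant probability measure on the space $\B_K$ of maps $N\to N$.
\begin{enumerate}
\item The map $\phi(y)=\exp\int\log F(y)\,dm(F)$ is a graded automorphism.
\item If $\n$ has no nonzero derivation of negative degree, then $m$ is the point mass at $\phi$.
\end{enumerate}
\end{prop}

Suppose first that $X$ is irreducible. If it is symmetric or of Carnot type, the Main Theorem follows from Proposition~\ref{prop.known} and Theorem~\ref{thm.gj}(1). We assume that it is neither until Subsection~\ref{subsec.red}.

\subsection{The action on $N_2$}
Take $H=H_2$ in Definition~\ref{def.fib}, so that $N^H=N_2$ and $P=N_1A$.

\begin{lemma}\label{lem.allfib}
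The map $\tau:P\to GL(\n_2)$ is a proper embedding, and every quasi-isometry of $X$ is $H_2$-fibered.
\end{lemma}

\begin{proof}
The kernel of $\mathfrak g_1\oplus\af_2$ acting on $\n_2$ is a sum of simple ideals of $\mathfrak g_1$. Such an ideal would commute with $\s_2$ and make $S$ reducible. So $\tau$ is injective on the Lie algebra. Its image is a connected group of real triangular matrices, hence closed and simply-connected. This proves the first claim.

An isometry normalizes $S_2$ and $N_2$. It fixes the class of $H_2$ in $\s_2/\n_2$, since that class is determined by $\tr(\ad H_2\ad Y)=\tr\ad Y$ for $Y\in\s_2$. So it descends to $N_2\backslash S=P$ and commutes there with $e^{tH_2}$. Thus isometries are $H_2$-fibered.

By Key Lemma~\ref{key}(3) it remains to treat $f$ with $h\circ f=h+O(1)$. Lemma~\ref{lem.bdry}, applied to some $H_0\in c_0$, gives $f(xe^v)\approx F(x)e^v$ for a homeomorphism $F$ of $N$. Let $v=H_2-\epsilon H_0$ with $\epsilon>0$ small. Then $x^{-1}x'\in N_2$ if and only if $d(xe^{tv},x'e^{tv})$ is bounded as $t\to+\infty$. So $F$ permutes the cosets of $N_2$, and $f$ is $H_2$-fibered.
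\end{proof}

\begin{notarem}\label{nota.H}
Let $\Hc_K$ be the set of homeomorphisms $F$ of $N_2$ such that for each $z\in P$ there are $z',z''\in P$ for which $\tau(z')^{-1}F\tau(z)$ and $\tau(z'')^{-1}F^{-1}\tau(z)$ are $K$-bi-Lipschitz. The union of the $\Hc_K$ is a group of bi-Lipschitz maps. We regard $S=N_2\rtimes\tau(P)$ as a closed subgroup of $\Aff(N_2)=N_2\rtimes\Aut(N_2)$. Then $S\Hc_KS=\Hc_K$.

Since $\tau$ is proper, $z$ determines $z'$ up to bounded distance. The formula $\hat F(xz)=F(x)z'$ defines a quasi-isometry of $X$ with constants depending only on $K$, and $\widehat{F_1F_2}\approx\hat F_1\hat F_2$. If $F$ comes from $f$ by Lemma~\ref{lem.bdry}, then $F\in\Hc_K$ with $K=O(1)$, and $\hat F\approx f$.

Let $B$ be the unit ball of $N_2$. The set $F(e)^{-1}F(\tau(z)B)$ lies between the $\tau(z')$-images of two fixed balls. Hence, for fixed $z$, the point $z'$ stays bounded as $F\in\Hc_K$ varies near a given homeomorphism. With the Arzel\`a--Ascoli theorem, this shows that $\Hc_K$ is closed in $\Homeo(N_2)$ and locally compact. It also shows that a subset of $\Hc_K$ is relatively compact exactly when $\hat F(e)$ is bounded on it.
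\end{notarem}

By the uniqueness in Lemma~\ref{lem.bdry}, a cobounded quasi-action of $G$ on $X$ gives a homomorphism $G\to\Homeo(N_2)$ with image in some $\Hc_K$. Let $\Gamma\subset\Hc_K$ be the closure of the image.

\subsection{Making the action affine}
We use a topological coupling in the sense of Gromov, equipped with an invariant measure as in Shalom \cite{Sh}. The idea of pairing a coupling with itself is due to Furman \cite{Fu}.

\begin{prop}\label{prop.aff}
There is $\omega\in\Hc_K$ with $\omega^{-1}\Gamma\omega\subset\Aff(N_2)$.
\end{prop}

\begin{proof}
Let $\Omega\subset\Hc_K$ be the closure of $\Gamma S$. The locally compact group $\Gamma$ acts freely and properly on $\Omega$ from the left. The quotient is compact, by coboundedness and~\ref{nota.H}. The amenable group $R=N_2\rtimes\{\delta_t\}\subset S$ acts on the right and preserves a probability measure $m$ on $\Gamma\backslash\Omega$. Integrating right Haar measure on $\Gamma$ over the fibers gives a nonzero Radon measure $\mu$ on $\Omega$. It is invariant under $R$, and each element of $\Gamma$ multiplies it by a constant.

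For $\omega\in\Omega$, let $\mu_\omega$ be the image of $\mu$ under $\omega'\mapsto\omega'^{-1}\omega$. This measure on $\Homeo(N_2)$ is invariant under left multiplication by $R$. Fix an integer $K'$. The $K'$-bi-Lipschitz maps are the maps $xF$ with $(x,F)\in N_2\times\B_{K'}$. On this set $\mu_\omega$ is the product of Haar measure with a finite measure $\nu_\omega$ on $\B_{K'}$.

For $\gamma\in\Gamma$, the measure $\nu_{\gamma\omega}$ is a positive multiple of $\nu_\omega$. For $y\in N_2$ we have
$$xF\circ y=xF(y)\,(F\cdot y),\qquad \delta_t^{-1}\circ xF\circ\delta_t=\delta_t^{-1}(x)\,(F\cdot\delta_t).$$
So for $r\in R$, the measure $\nu_{\omega r}$ is a positive multiple of $\nu_\omega\cdot r$. Normalize $\nu_\omega$ to have mass one whenever it is nonzero. It then depends only on $\Gamma\omega$, and $\int\nu_\omega\,dm$ is a finite $R$-invariant measure on $\B_{K'}$. By Propositions~\ref{prop.nik} and~\ref{prop.lin}(2), applied to its ergodic components, this measure is concentrated on automorphisms.

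Every map $\omega'^{-1}\omega$ is bi-Lipschitz. Letting $K'\to\infty$, we find $\omega$ such that $\omega'^{-1}\omega$ is affine for $\mu$-almost every $\omega'$. Since $\Aff(N_2)$ is closed, this holds on the support of $\mu$, which is $\Gamma$-invariant. For $\omega'$ in the support and $\gamma\in\Gamma$,
$$\omega^{-1}\gamma\omega=(\omega'^{-1}\omega)^{-1}\big((\gamma^{-1}\omega')^{-1}\omega\big)$$
is then affine.
\end{proof}

\subsection{Making the action isometric}
Conjugate the quasi-action by $\hat\omega$ and enlarge $K$, so that $\Gamma\subset\Aff(N_2)\cap\Hc_K$. Let $G'$ be the image of $G_1A_2$ in $\Aut(N_2)$. It is closed and contains $\tau(P)$ cocompactly. By \cite{Ms}, applied on each weight space of $\af_2$, it satisfies the hypothesis of Lemma~\ref{lem.par}.

If $\phi$ is the linear part of an element of $\Gamma$, the definition of $\Hc_K$ shows that $\phi\tau(P)$ is at finite Hausdorff distance from $\tau(P)$. Hence $\phi$ normalizes $G'$, and $\Gamma$ normalizes $N_2\rtimes G'$. Moreover $\Gamma\subset SC$, where $C$ is the compact set of $K$-bi-Lipschitz automorphisms. So the closure $\hat G$ of $(N_2\rtimes G')\Gamma$ is a Lie group in which $S$ is closed and cocompact. In particular it has finitely many components.

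Let $\hat K$ be a maximal compact subgroup of $\hat G$. The contractible group $S$ acts freely, properly and cocompactly on the contractible manifold $\hat G/\hat K$. The quotient is a closed contractible manifold, hence a point. Thus $\hat G$ acts on $S=\hat G/\hat K$ by isometries of a left-invariant metric.

For $\gamma\in\Gamma$ and $s\in S$, write $\gamma s=s'\kappa$ with $s'\in S$ and $\kappa\in\hat K$. The isometric action of $\gamma$ sends $s$ to $s'$. Since $\kappa\in\hat K\cap\Hc_K$, we have $\hat\kappa(e)\approx e$, and so $\hat\gamma(s)\approx s'$. The quasi-action is therefore uniformly close to this isometric action. Theorem~\ref{thm.gj}(1) conjugates the latter into $\I$. This proves the Main Theorem for irreducible $X$.

\subsection{The reducible case}\label{subsec.red}
We argue as in \cite{KL2}. By Key Lemma~\ref{key}(1), $G$ permutes the irreducible factors. Factors in one orbit are quasi-isometric and have the same Einstein constant. By the irreducible case and Remark~\ref{rem.isom}, they are isometric.

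Consider the orbit of $X^{(1)}$. The stabilizer of this factor has finite index, so it quasi-acts coboundedly on $X^{(1)}$. Let $q$ conjugate this quasi-action to an isometric action $\sigma$. For each $j$ in the orbit choose $\gamma_j$ taking $j$ to $1$, and put $q_j=q\circ f_{\gamma_j}:X^{(j)}\to X^{(1)}$. If $\gamma$ takes $i$ to $j$, then
$$q_jf_\gamma\approx\sigma(\gamma_j\gamma\gamma_i^{-1})q_i.$$
So $\prod q_j$ conjugates the quasi-action on these factors to the isometric action induced from $\sigma$. Doing this for each orbit completes the proof of the Main Theorem. \qed

\section{Technical lemmas on random bi-Lipschitz maps}\label{sec.tech}

We prove Proposition~\ref{prop.lin}. Let $m$ be an ergodic $R$-invariant probability measure on $\B_K$, with support $\Sc$. We use the identity $F(xy)=F(x)\,(F\cdot x)(y)$ and two forms of the Mautner phenomenon \cite{Mo}:
\begin{itemize}
\item[(M1)] A function in $L^2(m)$ invariant under the dilations is invariant under $N$, and hence is constant.
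\item[(M2)] A function in $L^2(m)$ invariant under a one-parameter subgroup of $N$ is invariant under its normal closure in $N$.
\end{itemize}
Subgroups in this section are closed and connected. The first lemma is stated for maps $N\to N'$, so that it can be applied to quotients.

\begin{lemma}\label{lem.straight}
If $N$ is nontrivial, there are nontrivial graded normal subgroups $D\subset N$ and $D'\subset N'$ such that all $F\in\Sc$ restrict to one and the same isomorphism $D\to D'$, and $F\cdot r=F$ for $r\in D$.
\end{lemma}

\begin{proof}
Call a graded subgroup \emph{straight} if all $F\in\Sc$ have the same restriction to it. That restriction is then a homomorphism.

Let $\lambda$ be the least degree in $\n$ and $0\ne Y\in V_\lambda$. The degree $\mu$ component of $\log(F(\exp tY)^{-1}F(\exp(t+s)Y))$ is $O(|s|^{\mu/\lambda})$. The curve $F(\exp tY)$ is not constant, so $\n'$ has a degree at most $\lambda$. By symmetry, $\lambda$ is also the least degree in $\n'$. Thus the curve is Lipschitz, with left-invariant derivative in $V'_\lambda$. By Fubini's theorem the derivative at $t=0$ exists for almost every $F$. It is invariant under dilations, so it equals a constant $Y'$ by (M1). Hence $F(\exp tY)=\exp tY'$ on $\Sc$.

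Let $\bar D$ be the normal closure of $\exp\R Y$. Let $D$ be a maximal straight subgroup between $\exp\R Y$ and $\bar D$, with homomorphism $\phi$. If $w\in N$ normalizes $D$ and $r\in D$, then
\begin{equation}\label{poly}
(F\cdot r)(w)=\phi(r)^{-1}F(w)\,\phi(w^{-1}rw).
\end{equation}
The right side is polynomial in $\log r$ and the left side is bounded, so both are constant. By (M2), the continuous function $F\mapsto F(w)$ on $\Sc$ is $\bar D$-invariant.

It follows that each $F$ restricts to a homomorphism on the normalizer $D_+$ of $D$ in $\bar D$. This homomorphism is graded, so it is a dilation-invariant function of $F$. By (M1), $D_+$ is straight. Hence $D_+=D$, and $D=\bar D$ by nilpotency. Now \eqref{poly} holds for all $w\in N$. It shows that $F\cdot r=F$, and that $D'=\phi(D)$ is normal.
\end{proof}

The maps $F\in\Sc$ descend to uniformly bi-Lipschitz maps $N/D\to N'/D'$, and $m$ descends to an ergodic measure. Take $N'=N$ and iterate. We obtain chains of graded normal subgroups
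$$1=D_0\subset\dots\subset D_n=N,\qquad 1=D'_0\subset\dots\subset D'_n=N,$$
with $F(D_i)=D_i'$ and the following property:
\begin{itemize}
\item[$(*)$] All $F\in\Sc$ induce the same isomorphism $D_{i+1}/D_i\to D'_{i+1}/D'_i$. For $r\in D_{i+1}$ and $y\in N$, we have $(F\cdot r)(y)\equiv F(y)$ modulo $D'_i$.
\end{itemize}

The next lemma averages out an abelian error. Averaging is used for a similar purpose by Dymarz and Xie \cite{DX}.

\begin{lemma}\label{lem.bary}
Let $D\subset N$ be a graded subgroup, $m'$ a $D$-invariant probability measure on $\Sc$, and $V$ an abelian normal subgroup of $N$. Suppose that, for each $y\in D$, all $F(y)$ with $F\in\Sc$ lie in one coset of $V$. Then $y\mapsto\exp\int\log F(y)\,dm'$ is a graded homomorphism on $D$, and its value at $y$ lies in that coset.
\end{lemma}

\begin{proof}
By the Campbell--Hausdorff formula, $\log$ maps each coset of $V$ onto an affine subspace, and multiplication $Vx\times Vx'\to Vxx'$ is an affine map in these coordinates. Averaging $F(yy')=F(y)(F\cdot y)(y')$ shows that the map is a homomorphism. It is graded because the balls $\{|y|\le r\}$ are convex in logarithmic coordinates.
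\end{proof}

Let $J\subset N\times N$ be generated by the graphs of all $F\in\Sc$. It is a graded connected subgroup that projects onto both factors. So
$$M=\{x:(x,e)\in J\},\qquad M'=\{x:(e,x)\in J\}$$
are graded normal subgroups, and all $F\in\Sc$ induce the same isomorphism $N/M\to N/M'$. In particular $F(M)=M'$.

\begin{lemma}\label{lem.ab}
The group $M'$ is abelian.
\end{lemma}

\begin{proof}
Put $M_i=M\cap D_i$ and $M_i'=M'\cap D_i'$, so that $F(M_i)=M_i'$. We show by induction that $M'_i$ is central in $M'$. Assume this for $i$.

By $(*)$, for $r\in M_{i+1}$ the coset $F(r)M'_i$ does not depend on $F$. Let $m_F$ be the ergodic component of $m$ through $F$ for the action of $M_{i+1}$. Lemma~\ref{lem.bary}, applied to $m_F$, gives a graded homomorphism $\psi_F:M_{i+1}\to M'_{i+1}$. Since $R$ normalizes $M_{i+1}$, it permutes the ergodic components. Hence $\psi_{F\cdot\delta_t}=\delta_t^{-1}\psi_F\delta_t=\psi_F$, and by (M1) $\psi_F$ equals a fixed $\psi$ almost everywhere. Note that $M'_{i+1}=\psi(M_{i+1})M'_i$.

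Fix $y\in N$ and $r\in M_{i+1}$, and put $r'=yry^{-1}$. By $(*)$, the element $b(F)=(F\cdot r')(y)F(y)^{-1}$ lies in $M'_i$. Expanding $F(yr)=F(r'y)$ gives
\begin{equation}\label{equiv}
\Ad(F(y))\log(F\cdot y)(r)=\log F(r')+\log b(F).
\end{equation}
Integrate this over a typical ergodic component. Since $M'_i$ is central in $M'$, property $(*)$ shows that the restriction of $\Ad(F(y))$ to $\mathfrak m'$ is an $M_{i+1}$-invariant function of $F$. So it is constant on the component. The Birkhoff sums of $\log b$ along $r'$ equal $\log((F\cdot r'^j)(y)F(y)^{-1})$ and are bounded, so $\log b$ has integral zero. We obtain
$$F(y)\,\psi(r)\,F(y)^{-1}=\psi(yry^{-1})$$
for almost every $F$, and then for all $F\in\Sc$. The relation $x'\psi(r)x'^{-1}=\psi(xrx^{-1})$ therefore holds for all $(x,x')\in J$. Taking $x=e$ shows that $M'$ centralizes $\psi(M_{i+1})$, which completes the induction.
\end{proof}

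\begin{proof}[Proof of Proposition~\ref{prop.lin}]
(1) By Lemmas~\ref{lem.bary} and~\ref{lem.ab}, $\phi$ is a graded homomorphism. For $r\in D_{i+1}$, all $F(r)$ lie in one coset of $M'_i$, and so does $\phi(r)$. Hence $\phi$ induces the isomorphisms in $(*)$ and is bijective.

(2) Replace each $F$ by $\phi^{-1}F$, so that $\phi$ is the identity. Let $\pi$ be the representation of $N$ on $L^2(m)$, and define $z(y)\in L^2(m)\otimes\mathfrak m'$ by $z(y)(F)=\log(F(y)y^{-1})$. Then $z(y)$ has mean zero and
$$z(yy')=z(y)+\Ad(y)\pi(y)z(y').$$
Averaging in $y'$ against a bump function shows that $z$ differs from a smooth cocycle by a coboundary. So for each smooth vector $\xi$ of $\pi$, the function $z_\xi(y)=\int z(y)\xi\,dm$ is smooth. Let $\eta_\xi:\n\to\mathfrak m'$ be its differential at $e$. The derivative of $z_\xi$ at $y$ along a left-invariant field $Y$ is $\Ad(y)\eta_{\pi(y)^{-1}\xi}Y$. Differentiating again,
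\begin{equation}\label{mc}
\eta_\xi[Y,Y']=[\eta_\xi Y,Y']+[Y,\eta_\xi Y']-\eta_{Y\xi}Y'+\eta_{Y'\xi}Y.
\end{equation}

For $Y\in V_\lambda$, the degree $\mu$ component of $z(\exp tY)$ is uniformly $O(|t|^{\mu/\lambda})$. So $\eta_\xi Y$ has no component of degree greater than $\lambda$. The functions $z(\exp tY)_\lambda/t$ are bounded and converge against smooth vectors as $t\to0$, so they converge weakly in $L^2$. The limit is dilation-invariant and has mean zero, so it vanishes by (M1). Thus every homogeneous component of every $\eta_\xi$ has negative degree.

Suppose that some component is nonzero. As in Tanaka's theory of prolongations, consider the largest degree $-j$ that occurs for any $\xi$. Take $Y\in V_\lambda$ and $Y'\in V_{\lambda'}$ in \eqref{mc} and project to $V_{\lambda+\lambda'-j}$. The last two terms involve only degrees at most $\lambda'-j$ and $\lambda-j$, so they disappear. Hence the degree $-j$ component of each $\eta_\xi$ is a derivation, contrary to the hypothesis. Therefore all $\eta_\xi$ vanish, and $z=0$.
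\end{proof}

\begin{cor}\label{cor.lin}
If $f$ is $H$-fibered, there is $\phi\in\Aut(N^H)$ such that the set $\{\tau(\bar fz)^{-1}\phi\,\tau(z):z\in P\}$ is relatively compact in $\Aut(N^H)$.
\end{cor}

\begin{proof}
Consider the maps $F$ with $F(e)=e$ for which all $\tau(\bar fz)^{-1}F\tau(z)$ are $K$-bi-Lipschitz. For large $K$ they form a nonempty set, by Lemma~\ref{lem.bdry}. This set is a compact subset of some $\B_{K'}$, and it is $R$-invariant because $\tau(P)$ commutes with the dilations. Choose an ergodic invariant measure on it, and let $\phi$ be given by Proposition~\ref{prop.lin}(1). By convexity, $|\tau(\bar fz)^{-1}\phi\tau(z)y|\le K|y|$. Bi-Lipschitz maps distort Haar measure by a bounded factor, so $\det\tau(z)/\det\tau(\bar fz)$ is bounded away from zero. Hence the inverses are bounded too.
\end{proof}

\section{Proof of the Key Lemma~\ref{key}}\label{sec.key}

In rank one, (1) is empty and (3) follows from Proposition~\ref{prop.known}(3) by composing with a translation in $A$. Statement (2) for $X$ follows from (2) for $X\times X$. So we assume $k\ge2$.

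In this section, geodesics and convexity refer to the metric of Lemma~\ref{lem.npc}, while $\I$ is still the isometry group of the Einstein metric. Let $\Q$ be the group of quasi-isometries of $S$ modulo finite distance.

\subsection{The chamber graph}
The first lemma is an argument of Oseledets type; compare \cite{Ka}.

\begin{lemma}\label{lem.ray}
Every geodesic ray is asymptotic to a ray $t\mapsto xe^{tv}$.
\end{lemma}

\begin{proof}
For $H\in c_0$, the Hessian of $\langle h,H\rangle$ is $-\ad H\le0$. So along a ray $\gamma$ the quotient $h(\gamma(t))/t$ has a limit $v$. By convexity of the distance, it suffices to prove the following claim: a sequence $s_n$ with bounded steps and $h(s_n)=nv+o(n)$ is at distance $o(n)$ from some $xe^{nv}$.

We induct on $\dim N$. The argument uses only \eqref{dist}, which does not require $\af$ to act faithfully. Let $Z\cong\R$ be a central subgroup of $N$ inside a root group $\exp\n_\beta$. By the claim for $S/Z$, the point $s_n$ is at distance $o(n)$ from $xz_ne^{nv}$ with $z_n\in Z$. By \eqref{dist}, $|z_{n+1}-z_n|\le e^{n\beta(v)+o(n)}$. Put $z=\lim z_n$ if $\beta(v)<0$, and $z=0$ otherwise. Then $|z_n-z|\le e^{n\beta(v)+o(n)}$, so $s_n$ is at distance $o(n)$ from $xze^{nv}$.
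\end{proof}

The Tits cone $T$ of $S$ therefore consists of the classes $[x,v]$ of the rays $xe^{tv}$. By \eqref{dist},
\begin{equation}\label{tits}
d([x,v],[x',v'])\asymp|v-v'|+\max\{(-\beta(v))^+:\beta\in\supp(x^{-1}x')\}.
\end{equation}
So $[x,v]=[x',v']$ exactly when $v=v'$ and $x^{-1}x'\in N(v):=\exp\sum_{\beta(v)\ge0}\n_\beta$.

Embed $T$ in one asymptotic cone of $S$ with constant base point. The group $\Q$ acts on that cone by homeomorphisms. By Proposition~\ref{prop.kl}(2), $f$ maps $[x,\af]$ onto the cone over $\Lambda(f(xA))$, which lies in $T$. Hence $\Q$ acts on $T$ by homeomorphisms.

The \emph{walls} $\ker\beta$ cut $\af$ into open cones $c$. We call the sets $[x,c]\subset T$ \emph{chambers}, and put $C_0=[e,c_0]$. By \eqref{tits} each chamber is open in $T$. If $\alpha(v)=0$ and $e\neq y\in\exp\n_\alpha$, the points $[xy,v']$ with $\alpha(v')<0$ accumulate at $[x,v]$ from outside $[x,\af]$. By invariance of domain, $T$ is not a $k$-manifold near $[x,v]$. So the chambers are the components of the set of manifold points, and $\Q$ permutes them.

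\begin{notarem}\label{nota.graph}
Two chambers are \emph{adjacent} if their closures meet in a set of dimension $k-1$. The chambers whose closures contain this set form a \emph{panel}. The group $\Q$ acts on the resulting graph $\Cc$ and permutes the panels.

Let $U_\alpha=\exp\sum_{\beta\in\R\alpha}\n_\beta$. If $c$ and $c'$ are separated only by $\ker\alpha$, with $\alpha>0$ on $c$, then $N(c)=U_\alpha N(c')$. The panels are thus the sets
$$\{[x,c]\}\cup\{[xy,c']:y\in U_\alpha\}.$$
The \emph{apartment} $\Sigma_x$ is the finite set of all chambers $[x,c]$. Every apartment contains $C_0$. We record three consequences.
\begin{enumerate}
\item[(a)] The map $[x,c]\mapsto c$ does not increase distance. So the distance in $\Cc$ between two chambers of $\Sigma_x$ is the number of walls separating them.
\item[(b)] Each panel has a unique chamber nearest to $C_0$. The stabilizer of the panel in $N$ is transitive on its other chambers.
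\item[(c)] The chambers farthest from $C_0$ are the $[x,-c_0]$. The union of the shortest paths from $C_0$ to $[x,-c_0]$ is $\Sigma_x$.
\end{enumerate}
\end{notarem}

The next lemma is a version of the Morse lemma of Lang and Schroeder \cite{LS}. Its proof uses the extension argument of \cite{BKS}.

\begin{lemma}\label{lem.morse}
Let $Q$ be a $k$-dimensional quasiflat and $W$ a closed convex set with $\Lambda(Q)\subset\partial W$. Then $Q$ lies within distance $O(1)$ of $W$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop.kl}(2), $d(\cdot,W)$ grows sublinearly on $Q$. Given $q_0\in Q$, choose $q_1\in Q$ maximizing $d(q,W)-\frac12d(q,q_0)$ to within $1$. Then $r=d(q_1,W)\ge d(q_0,W)-1$, and $d(q,W)\le r+1+\frac12d(q,q_1)$ on $Q$.

If the lemma fails, there are such data with fixed quasiflat constants and $r\to\infty$. Rescale by $r$ and pass to an asymptotic cone $S_\infty$ based at $q_1$. We get a bi-Lipschitz copy $Q_\infty$ of $\R^k$, a closed convex set $W_\infty$, and $q_\infty\in Q_\infty$ with
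$$d(q_\infty,W_\infty)=1,\qquad d(q,W_\infty)\le1+\tfrac12d(q,q_\infty)\quad(q\in Q_\infty).$$
Let $w\in W_\infty$ be nearest to $q_\infty$. Let $D\subset Q_\infty$ be a closed disc about $q_\infty$, and $D'$ the geodesic cone from $w$ over $\partial D$. If $q_\infty$ were on a segment from $w$ to $q\in\partial D$, convexity would give $d(q,W_\infty)=1+d(q,q_\infty)$. So $q_\infty\notin D'$.

Collapse to a point everything in $D\cup D'$ outside a small subdisc of $D$ about $q_\infty$. This gives a map to the $k$-sphere of degree one on the cycle $D-D'$. It extends to an open neighborhood $O$ of $D\cup D'$. Thus $H_{k+1}(S_\infty,O)\cong H_k(O)\ne0$, contradicting Proposition~\ref{prop.kl}(1).
\end{proof}

\begin{lemma}\label{lem.flat}
If $f^{-1}C_0\in\Sigma_x$, then $f\Sigma_x=\Sigma_{x'}$ for some $x'$, and $f(xA)$ is at Hausdorff distance $O(1)$ from $x'A$.
\end{lemma}

\begin{proof}
Let $f^{-1}C_0=[x,c]$. By (a), $[x,-c]$ is separated from it by all the walls, and every chamber of $\Sigma_x$ is on a shortest path between the two. By (c), $f\Sigma_x\subset\Sigma_{x'}$ for some $x'$, and equality follows by counting. Now apply Lemma~\ref{lem.morse} to $f(xA)$ and to $f^{-1}(x'A)$.
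\end{proof}

\subsection{Proof of statements (1) and (2)}
The graph $\Cc$ is the Cartesian product of the graphs $\Cc^{(j)}$ of the irreducible factors. (For a factor of rank one, this is a complete graph.) The next lemma adapts the unique factorization of graphs \cite{Sa}.

\begin{lemma}\label{lem.graph}
Every automorphism of $\Cc$ is a product of isomorphisms $\Cc^{(j)}\to\Cc^{(\sigma j)}$, for some permutation $\sigma$.
\end{lemma}

\begin{proof}
We first show that $\Cc^{(j)}$ is not a nontrivial product. Given a product of two graphs, color each edge by the factor in which it moves. Triangles, and hence panels, have one color. Edges $pp'$ and $qq'$ of different colors satisfy
$$d(p,q)+d(p',q')=d(p,q')+d(p',q).$$
By (a), this fails for two edges of an apartment that cross the same wall. So an apartment $\Sigma_x$ determines a partition $\Delta'\sqcup\Delta''$ of the roots by color.

By (c), $\Sigma_x$ is a product of subgraphs of the two factors. Hence every cone cut out by $\Delta'$ meets every cone cut out by $\Delta''$. A nonzero linear form in the spans of both $\Delta'$ and $\Delta''$ would be positive on some cone of the first kind and negative on some cone of the second. So the spans are independent, and by irreducibility $\Sigma_x$ has only one color. It meets every panel through $C_0$ in an edge. So all edges at $C_0$ have one color, and the product is trivial.

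A \emph{layer} of $\Cc$ is obtained by fixing all coordinates but one. Layers are convex, and a convex subgraph of a product is a product. So an automorphism maps each layer into a layer, and, by considering its inverse, onto one. Two layers have the same direction exactly when the distance to one is constant on the other. Hence the automorphism permutes the directions, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem.triv}
If $f$ preserves the $l$-th coordinate of every chamber, then $\pr_l\circ f\approx\pr_l$, where $\pr_l:S\to S^{(l)}$ is the projection.
\end{lemma}

\begin{proof}
For $x\in N^{(l)}$, the set $W_x=\pr_l^{-1}(xA^{(l)})$ is totally geodesic and is a union of flats $x'A$. By Lemma~\ref{lem.morse}, $f(W_x)$ lies within $O(1)$ of $W_x$. Let $\pr_l(p)=xe^v$, and choose $y\in N^{(l)}$ with $\|y_\beta\|=e^{\beta(v)}$ for all roots $\beta$ of $S^{(l)}$. Then $p$, and hence $f(p)$, is within $O(1)$ of both $W_x$ and $W_{xy}$. By \eqref{dist}, $\pr_lf(p)\approx xe^{v'}$ with $\beta(v')\ge\beta(v)-O(1)$ for all these roots. The same argument for $f^{-1}$ gives the reverse inequalities. So $v'=v+O(1)$.
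\end{proof}

Let $f$ be a quasi-isometry, with permutation $\sigma$. For $s\in\prod_{i\ne j}S^{(i)}$, the map $fsf^{-1}$ preserves the $\sigma j$-th coordinate of every chamber, and its constants do not depend on $s$. By Lemma~\ref{lem.triv}, $\pr_{\sigma j}f(sp)\approx\pr_{\sigma j}f(p)$. Together with the same statement for $f^{-1}$, this proves (1).

The isometries at finite distance from the identity act trivially on $\Cc$. By Lemma~\ref{lem.triv} they have uniformly bounded displacement, so they form a relatively compact normal subgroup of $\I$. Such a subgroup lies in every isotropy group. This proves (2).

\subsection{Quasi-isometries that fix $C_0$}
From now on $S$ is irreducible. Let $\Q_0$ be the stabilizer of $C_0$. For $f\in\Q_0$, Lemma~\ref{lem.flat} gives a bijection $F$ of $N$ with $f\Sigma_x=\Sigma_{F(x)}$, and uniform quasi-isometries $\varphi_x$ of $\af$ with $f(xe^v)\approx F(x)e^{\varphi_x(v)}$.

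\begin{lemma}\label{lem.height}
There are $L_f\in GL(\af)$ and $b\in\af$ with $h\circ f=L_fh+b+O(1)$. The maps $L_f$ form a finite group, and each is induced by an automorphism of $S$ that lies in $\I$.
\end{lemma}

\begin{proof}
The intersection $\Sigma_x\cap\Sigma_{xy}$ consists of the $[x,c]$ such that all roots in $\supp y$ are positive on $c$. It is half of $\Sigma_x$ exactly when $e\ne y\in U_\alpha$ for some $\alpha$. So, for fixed $x$, there is a permutation $\ker\alpha\mapsto\ker\alpha'$ of the walls with $F(xU_\alpha)=F(x)U_{\alpha'}$.

By \eqref{dist}, the flat $xyA$ with $e\neq y\in U_\alpha$ runs close to $xA$ along a half-space $\{\alpha\ge t\}$ and diverges linearly from it elsewhere. Every $t$ occurs. Hence $\varphi_x$ maps each such half-space within Hausdorff distance $O(1)$ of a half-space $\{\alpha'\ge t'\}$. It follows that
$$\alpha'\circ\varphi_x=u_\alpha\circ\alpha+O(1)$$
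for a locally bounded function $u_\alpha$. The same holds for $\varphi_x^{-1}$.

Since $S$ is irreducible and $k\ge2$, we can write $\alpha=\sum_{i=1}^nc_i\beta_i$ with independent roots $\beta_i$, nonzero $c_i$, and $n\ge2$. On the preimage under $\varphi_x$ of $\bigcap\ker\beta_i'$, all $\beta_i$ are bounded, and hence so is $\alpha$. Thus $\alpha'$ is bounded on $\bigcap\ker\beta'_i$, so it lies in the span of the $\beta_i'$.

Given $s,t\in\R$, choose $v_1,v_2$ with $\alpha(v_1)=s$, $\alpha(v_2)=t$, and $\beta_i(v_j)=0$ for $i\ne j$. Every $\beta'_i$ is $O(1)$ on
$$\varphi_x(v_1+v_2)-\varphi_x(v_1)-\varphi_x(v_2)+\varphi_x(0),$$
and therefore so is $\alpha'$. Hence $u_\alpha(s+t)-u_\alpha(s)-u_\alpha(t)+u_\alpha(0)=O(1)$, and $u_\alpha$ is within $O(1)$ of an affine function. As the roots span $\af^*$, we get $\varphi_x(v)=L_xv+b_x+O(1)$. Any two flats $xA$ and $x'A$ are within distance $1$ along a translate of $c_0$. So $L_x=L_{x'}$ and $b_x=b_{x'}+O(1)$, which proves the first statement.

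The map $f\mapsto L_f$ is a homomorphism, and $L_f$ permutes the walls and preserves $c_0$. If it preserves each wall, then every root is an eigenvector. By irreducibility, $L_f$ is then a scalar $\kappa>0$. Grade $N$ by an element of $c_0$. Then $F$ maps balls of radius $r$ to sets comparable to balls of radius $r^\kappa$. Counting disjoint unit balls in a large ball gives $\kappa=1$. So the $L_f$ form a finite group.

This group fixes some $H\in c_0$, and $f$ is $H$-fibered with $P=A$. Corollary~\ref{cor.lin} gives $\phi\in\Aut(N)$ with $\tau(e^{-L_fv})\phi\,\tau(e^v)$ bounded in $v$. Since $\tau(A)$ is diagonalizable over $\R$, this expression is constant. So $xe^v\mapsto\phi(x)e^{L_fv}$ is an automorphism of $S$. The group $\Aut(S)_0$ fixes each root and so acts trivially on $S/N$. Remark~\ref{rem.comp} now gives the last statement.
\end{proof}

Composing $f$ with the inverse of that isometry and with a translation in $A$ proves (3) for $f\in\Q_0$. It remains to show that $\Q C_0=\I C_0$.

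\subsection{Quasi-isometries that move $C_0$}

\begin{prop}\label{prop.refl}
Let $\pi$ be a panel containing $C_0$ whose stabilizer $\Pc$ in $\Q$ is $2$-transitive on $\pi$. Then $\pi\subset\I C_0$.
\end{prop}

\begin{proof}
Write $\pi=\{C_0\}\cup UC_1$, where $U=U_\alpha$ and $C_1=[e,c_1]$. The group $U$ acts freely on $UC_1$. Put $\af_0=\ker\alpha$, and choose $H$ interior to the common face of $c_0$ and $c_1$. In Definition~\ref{def.fib} we then have $N^H=N(c_1)$ and $P=UA$.

\medskip
\emph{Step 1: a $2$-transitive subgroup of $\Pc$ consists of $H$-fibered maps.}
The group $S_0=N^H\exp\af_0$ fixes every chamber of $\pi$. For $f\in\Pc$ and $s\in S_0$, so does $f_s=fsf^{-1}$. Since $S_0$ is divisible, the homomorphism $s\mapsto L_{f_s}$ into a finite group is trivial. Thus $f_s(xe^v)\approx F_s(x)e^{v+b(s)}$. As $\Sigma_x\cap\pi=\{C_0,[x,c_1]\}$, we have $F_s(x)\in xN^H$. Hence
$$\pr f(sp)\approx\pr f(p)\,e^{b(s)}.$$

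The function $b$ is locally bounded, and $b(ss')=b(s)+b(s')+O(1)$. Each element of $N^H$ is conjugate in $S_0$ into the unit ball, so $b=O(1)$ on $N^H$. On $\af_0$, we have $b(e^v)=\ell_fv+O(1)$ with $\ell_f$ linear. The same applies to $f^{-1}$. So $f$ descends to a quasi-isometry $\bar f$ of $P$ with
$$\bar f(ze^v)\approx\bar f(z)e^{\ell_fv}\qquad(v\in\af_0).$$
The lines $ze^{tv}$ are all at finite distance from one another, and so are their images. This forces $\ell_fv\in\af_0$.

Thus $\ell:\Pc\to GL(\af_0)$ is a homomorphism. Its kernel $\Pc_1$ consists of $H$-fibered maps and contains $P$. It is $2$-transitive on $\pi$, since it contains all $\Pc$-conjugates of $U$.

\medskip
\emph{Step 2: a linear group with two Bruhat cells.}
Consider the pairs $(\phi,f)\in\Aut(N^H)\times\Pc_1$ for which $\{\tau(\bar fz)^{-1}\phi\,\tau(z):z\in P\}$ is relatively compact. They form a group, which contains $(\tau(z),z)$ for $z\in P$. By Corollary~\ref{cor.lin} it projects onto $\Pc_1$. Let $G_\pi\subset GL(\n^H)$ be its other projection.

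Suppose that $f$ preserves $\{C_0,C_1\}$. By Lemma~\ref{lem.flat}, $f(A)$ is near a flat $xA$ with $C_1\in\Sigma_x$, that is, with $x\in N^H$. So $\bar f(A)$ is at finite Hausdorff distance from $A$. By Lemma~\ref{lem.par}, $\phi$ normalizes $\tau(A)$. By irreducibility $\tau$ is injective on $A$, so $\phi\tau(e^v)\phi^{-1}=\tau(e^{Lv})$ for a linear map $L$. It has finite order because it permutes the weights. The point $\bar f(e^v)$ stays at bounded distance from $e^{Lv}$. Hence $L$ fixes $\af_0$ pointwise and $fC_0=[x,Lc_0]$. So $L$ is the identity if $f$ fixes $C_0$, and otherwise $L$ is a reflection with $Lc_0=c_1$.

Fix a pair $(w,f_w)$ such that $f_w$ interchanges $C_0$ and $C_1$, and let $L$ be its reflection. Choose $v_0$ with $Lv_0=-v_0$ and $\alpha(v_0)>0$, and put $E=\tau_*(v_0)$. Then $\Ad(w)E=-E\neq0$. Decompose $\gl(\n^H)=\gl^-\oplus\gl^0\oplus\gl^+$ by the sign of the eigenvalues of $\ad E$. Let $Q^+$ be the parabolic subgroup generated by $\exp\gl^+$ and the centralizer of $E$. Then $\tau(U)\subset\exp\gl^+$ and $w\notin Q^+$.

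Let $Z\subset G_\pi$ come from the pairs that fix both $C_0$ and $C_1$. It centralizes $E$. Put $B=\tau(U)Z\subset Q^+$. Since $U$ is transitive on $\pi\setminus\{C_0\}$, a pair $(\phi,f)$ has $\phi\in B$ if $fC_0=C_0$, and $\phi\in\tau(U)wB$ otherwise. Therefore
$$G_\pi=B\sqcup\tau(U)wB,\qquad B=G_\pi\cap Q^+,\qquad \tau(U)=G_\pi\cap\exp\gl^+.$$
If $y\in U$ and $\tau(y)=1$, the pair $(1,f_wyf_w^{-1})$ must fix $C_0$. Then $y$ fixes $C_1$, so $y=e$. Thus $\tau$ is injective on $U$.

\medskip
\emph{Step 3: a simple group of rank one.}
Let $\Lc$ be the connected Lie group generated by $\tau(U)$ and $w\tau(U)w^{-1}=G_\pi\cap\exp\gl^-$. It is normalized by $Z$ and $w$, so it is normal in $G_\pi$. So is its solvable radical $\mathcal R$.

If $\mathcal R\not\subset B$, then $wz\in\mathcal R\tau(U)$ for some $z\in Z$. The group $\mathcal R\tau(P)$ is connected and solvable. By Lie's theorem $\Ad(wz)E-E=-2E$ is nilpotent, which is false. So $\mathcal R\subset B\cap wBw^{-1}$, and its Lie algebra lies in $\gl^0$. Being an ideal, it commutes with $\lf^\pm=\lf\cap\gl^\pm$, which generate $\lf$. So $\lf$ is reductive with center in $\gl^0$. Then $\lf^\pm=[E,\lf^\pm]\subset[\lf,\lf]$, and $\lf$ is semisimple.

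As $\Lc\not\subset B$, it contains some $wz$ with $z\in Z$. Hence $-2E=\Ad(wz)E-E\in\lf$. The group $\Lc\cap B$ is the parabolic subgroup of $\Lc$ determined by $E$. Its unipotent radical $\tau(U)$ has at most two orbits on $\Lc/(\Lc\cap B)$. By the Bruhat decomposition, the orbit of $E$ under the restricted Weyl group has at most two elements, so it is $\{\pm E\}$. Since $\lf^\pm$ generate $\lf$, the element $E$ has a nonzero component in each simple ideal. So its Weyl orbit spans a maximal split abelian subalgebra. Thus $\Lc$ has real rank one, with Iwasawa decomposition $\Lc=\tau(U)\exp(\R E)K$. The group $K$ is compact because $\Lc$ is linear.

\medskip
\emph{Step 4: conclusion.}
The group $\Lc$ commutes with $\tau(\exp\af_0)$, so we may form
$$\hat G=N^H\rtimes(\Lc\times\exp\af_0).$$
It contains $S$, which acts simply transitively on $\hat G/K$. An element $\kappa\in K$ with $\Ad(\kappa)E=-E$ is then an isometry of a left-invariant metric on $S$. It satisfies $\kappa(e^v)=e^{Lv}$, so $\kappa C_0=C_1$.

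By Theorem~\ref{thm.gj}(1) and Remark~\ref{rem.comp}, $\psi\kappa\psi^{-1}\in\I$ for some $\psi\in\Aut(S)_0$. Automorphisms fix $C_0$, the only chamber fixed by $N$. The connected group $\Aut(S)_0$ preserves each of the finitely many panels through $C_0$. So $\psi\kappa\psi^{-1}$ moves $C_0$ to another chamber of $\pi$. Since $U\subset\I$, the proposition follows.
\end{proof}

\begin{proof}[Completion of the proof of the Key Lemma]
Suppose that $\Q C_0\ne\I C_0$, and choose $C\in\Q C_0\setminus\I C_0$ as near as possible to $C_0$. Let $C'$ follow $C_0$ on a shortest path to $C$, and let $\pi$ be the panel containing $C_0$ and $C'$. Transport property (b) of~\ref{nota.graph} by an element of $\Q$ taking $C_0$ to $C$. It shows that the stabilizer of $\pi$ has a subgroup that fixes $C'$ and is transitive on $\pi\setminus\{C'\}$. By (b) itself, it also has a subgroup that fixes $C_0$ and is transitive on $\pi\setminus\{C_0\}$. So it is $2$-transitive.

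By Proposition~\ref{prop.refl}, $C'=\iota C_0$ for some $\iota\in\I$. Then $\iota^{-1}C$ lies in $\Q C_0\setminus\I C_0$ and is nearer to $C_0$ than $C$ is. This contradiction shows that every quasi-isometry can be moved into $\Q_0$ by an isometry. Statement (3) now follows from Lemma~\ref{lem.height}.
\end{proof}

\section{Limits of the theorem}\label{sec.ext}

Neither hypothesis of the Main Theorem can simply be dropped.

\begin{example}
Tukia \cite{Tu1} constructed uniformly quasiconformal groups of the $n$-sphere, $n\ge3$, that are not quasiconformally conjugate to M\"obius groups. They give quasi-actions on real hyperbolic $(n+1)$-space that are not quasi-conjugate to isometric actions. So coboundedness is needed.
\end{example}

\begin{example}
The product of the hyperbolic plane with a line is an expanding Ricci soliton. By \cite[Example 1.6]{GJ}, the same solvable group has a second left-invariant metric whose connected isometry group has the same dimension but is not isomorphic to that of the soliton. This group acts effectively and transitively on a contractible manifold, so it has no nontrivial compact normal subgroup. If the Main Theorem held for the soliton, the argument of Corollary~\ref{cor.lc} would embed this group in the isometry group of the soliton. (The continuity argument needs no change here, except that the limit points are translations of the line; one removes these by restricting to the semisimple Levi factor, on which an abstract homomorphism is continuous modulo them.) We do not pursue the quasi-action statement for solitons, and note only that the conclusion of Corollary~\ref{cor.hom} already fails for this one, by the example just cited.
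\end{example}

In the irreducible case, the Einstein condition enters the proof only through Theorem~\ref{thm.gj} and Proposition~\ref{prop.nik}. Section~\ref{sec.tech} and the construction of the rank-one group in Proposition~\ref{prop.refl} do not use it. We leave the following open.

\begin{question}
Does every group of Iwasawa type carry a left-invariant metric for which the conclusion of the Main Theorem holds?
\end{question}

\end{document}
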